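\documentclass[11pt,a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\own}{own}
\DeclareMathOperator{\lst}{list}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Var}{Var}

\title{Colouring 2-colourable 3-uniform hypergraphs with $n^{\eps}$ colours
in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Approximate colouring is now known to be NP-hard for every constant number of
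colours, while all known polynomial-time algorithms use $n^{\Omega(1)}$ colours.
We show that, in the two most basic cases, NP-hardness cannot be extended to any
polynomial number of colours unless the Exponential Time Hypothesis fails.

First, for all $\eps,\delta>0$, a 2-colourable 3-uniform hypergraph on $n$
vertices can be coloured with $n^\eps$ colours in deterministic time
$2^{O(n^\delta)}$. The best published polynomial-time algorithm uses about
$n^{1/5}$ colours.

Second, in the same time we find an independent set of size $n^{1-\eps}$ in any
graph that has an independent set of linear size.

Combined with known lower bounds, this classifies the pairs $(k,q)$ for which
subpolynomial-degree sum-of-squares colours $q$-colourable $k$-uniform
hypergraphs with $n^{o(1)}$ colours: they are exactly those with $k=2$, and
$(k,q)=(3,2)$.

Both algorithms rest on one covering theorem. If vectors are nearly orthogonal
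on average, then on an $n^{-\eps}$ fraction of them \emph{all} correlated pairs
are captured by a \emph{constant} number of partitions into polynomially smaller
pieces.
\end{abstract}

\section{Introduction}

A colouring of the vertices of a hypergraph is \emph{proper} if no edge is
monochromatic, and a set of vertices is \emph{independent} if it contains no
edge. Graphs are the 2-uniform hypergraphs. In \emph{approximate colouring} we
are given a $k$-uniform hypergraph on $n$ vertices that has a proper colouring
with $q$ colours, and we must find a proper colouring with $c\ge q$ colours. The
two smallest non-trivial instances are 3-colourable graphs and 2-colourable
3-uniform hypergraphs. The latter are the satisfiable instances of monotone
not-all-equal 3-SAT.

For constant $c$ these are promise constraint satisfaction problems, and they
have motivated much of that theory~\cite{BBKO}. Dinur, Regev, and
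Smyth~\cite{DRS} proved the hypergraph problem NP-hard for every constant $c$.
For graphs, Wrochna and \v{Z}ivn\'y~\cite{WZ} proved hardness for
$c=\binom{q}{\lfloor q/2\rfloor}-1$ and $q\ge4$. They also used the arc digraph
to reduce the conjecture that all constant gaps are hard to a single value of
$q$. That conjecture was proved in 2026~\cite{FMW,OAI}.

What remains is to find out how many colours are really needed. Algorithms use
$n^{\Omega(1)}$ colours, and the natural target for a hardness proof is $n^\eps$
colours for some fixed $\eps>0$. In this paper we show that NP-hardness cannot
reach this target, either for graphs or for 2-colourable 3-uniform hypergraphs,
unless NP has subexponential-time algorithms.

\subsection{Prior and related work}

For 2-colourable 3-uniform hypergraphs, Chen and Frieze~\cite{CF} and Alon,
Kelsen, Mahajan, and Ramesh~\cite{AKMR} gave the first polynomial-time
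algorithms. Krivelevich, Nathaniel, and Sudakov~\cite{KNS} reduced the number of
colours to $\widetilde O(n^{1/5})$, and we know of no published improvement.
Chlamt\'a\v{c} and Singh~\cite{CS} used semidefinite hierarchies to find
independent sets in 3-uniform hypergraphs. Fei, Minzer, and Wang~\cite{FMW}
showed that even finding an independent set of linear size is NP-hard for this
promise. For larger uniformity, Khot and Saket~\cite{KS} proved
quasi-NP-hardness for $2^{(\log n)^{\Omega(1)}}$ colours.

For $q$-colourable graphs, Karger, Motwani, and Sudan~\cite{KMS} use
$\widetilde O(n^{1-3/(q+1)})$ colours, and Alon and Kahale~\cite{AK} extended
their method to graphs with an independent set of linear size. For $q=3$ the
exponent fell several times in 2026~\cite{BHL,NT,Anand}, and the best bound we
know of is $O(n^{0.1537})$~\cite{DKYY}. The basic semidefinite relaxation has a
polynomial integrality gap~\cite{FLS}.

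With more time, 3-colourable graphs can be coloured with $O(n^\eps)$ colours in
time $2^{\widetilde O(n^{1-2\eps})}$, by Atserias and Dalmau~\cite{AD}, and in
time $2^{\widetilde O(n^{1-3\eps})}$, by Guruswami and Jain~\cite{GJ}. These
bounds approach $2^n$ as $\eps\to0$, so they are compatible with NP-hardness.

The closest work to ours is by Arora and Ge~\cite{AG}. They asked whether
semidefinite hierarchies can achieve $n^\eps$ colours, and analysed them on
graphs of low threshold rank and on distance-transitive graphs. Arora, Barak,
and Steurer~\cite{ABS} decompose any graph into pieces of low threshold rank,
which gives subexponential algorithms for unique games. Their decomposition
discards a constant fraction of the edges, and a colouring algorithm cannot
afford this.

\section{Results}

\subsection{Three-uniform hypergraphs}

\begin{theorem}[\textbf{Main Result \#1}]\label{thm:hyper}
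For all $\eps,\delta>0$ there is a deterministic algorithm that colours every
2-colourable 3-uniform hypergraph on $n$ vertices with $O(n^\eps)$ colours in
time $2^{O(n^\delta)}$.
\end{theorem}

A polynomial-time reduction enlarges its input only polynomially, and $\delta$
is arbitrary. This gives the following.

\begin{corollary}\label{cor:nohard}
Let $\eps>0$. If colouring 2-colourable 3-uniform hypergraphs with $n^\eps$
colours is NP-hard, even under Turing reductions, then
$\mathrm{NP}\subseteq\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$. In
particular, the Exponential Time Hypothesis fails.
\end{corollary}

\subsection{Graphs with a large independent set}

For graphs we need a much weaker promise than colourability.

\begin{theorem}[\textbf{Main Result \#2}]\label{thm:graph}
For all $\gamma,\eps,\delta>0$ there is a deterministic algorithm that, given a
graph on $n$ vertices with an independent set of size $\gamma n$, finds an
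independent set of size $\Omega(n^{1-\eps})$ in time $2^{O(n^\delta)}$.
\end{theorem}

By removing independent sets repeatedly, we can colour $q$-colourable graphs
with $O(n^\eps)$ colours in the same time, for every fixed $q$. So
Corollary~\ref{cor:nohard} holds for them too.

\subsection{The other uniformities}

Both algorithms round a relaxation that is implied by the sum-of-squares
hierarchy. For this hierarchy, no further case can be added.

\begin{theorem}\label{thm:class}
For integers $k,q\ge2$, the following are equivalent.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $k=2$ or $(k,q)=(3,2)$.
\item For all $\eps,\delta>0$ and all large $n$, every $n$-vertex $k$-uniform
hypergraph on which the degree-$n^\delta$ sum-of-squares relaxation of
$q$-colouring is feasible has chromatic number at most $n^\eps$.
\end{enumerate}
\end{theorem}

The implication (ii)$\Rightarrow$(i) follows from known lower bounds for random
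linear equations~\cite{Gri,Sch,Tul,KMOW}. We recall the argument in
Appendix~\ref{app:lower}.

\subsection{Methodology -- covers by few partitions}

A useful example is the arc digraph of a graph, the main tool of~\cite{WZ}. Its
vertices are the arcs $(a,b)$, and $(a,b)$ is adjacent to $(b,c)$. Each vertex
lies in only two small pieces, namely the arcs through $a$ and the arcs through
$b$, and each edge lies inside one piece. Such a structure is easy to exploit.
Suppose that we have $\ell$ partitions of the vertex set, and that every edge
lies inside a part of one of them. If each part can be coloured with $C$
colours, then the product of these colourings is proper and uses $C^\ell$
colours. The colourings of different parts need not agree in any way.

We find such partitions in every instance, with $\ell$ constant and with
polynomially smaller parts, at the price of keeping only an $n^{-\eps}$ fraction
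of the vertices. A recursion of constant depth then finishes the job. There are
three steps.

In Section~\ref{sec:cond} we condition a solution of the relaxation on
$n^{O(\delta)}$ vertices, as in~\cite{BRS,RT}. This gives vectors that are
nearly orthogonal on average, while every edge still contains a correlated pair.

In Section~\ref{sec:cover} we cover the correlated pairs. The method
of~\cite{ABS} does this with about $\log n$ partitions, which is too many, since
$C^{\log n}$ is already polynomial. We reduce their number to a constant by an
entropy argument. This suffices for graphs.

In Section~\ref{sec:triples} we treat edges of size three. Their three pairs may
be covered by three different partitions, and then the recursion does not see
the edge at all. We use the fact that the three correlations in a properly
2-coloured triple sum to $-1$. After a regularisation step, Bessel's inequality
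shows that $-1$ is exactly the extreme value that three separate pieces can
supply. So either the whole triple lies in one part, or equality nearly holds.
In the second case one pair of the triple is an edge of an auxiliary graph with
no short odd cycles, and such graphs have large independent sets.

\paragraph{Conventions.}
Throughout, $n$ is the number of vertices of the input. All parameters such as
$\eps,\delta,\gamma,\eta$ are small positive rational constants, and $n$ is
sufficiently large in terms of them. The \emph{relative size} of $S'\subseteq S$
is $|S'|/|S|$. Vectors are given to algorithms by their Gram matrix. We write
$[m]=\{1,\dots,m\}$.

\section{Conditioning}\label{sec:cond}

Fix $\delta$ and let $t=\lceil n^{2\delta}\rceil$. We treat both problems
together. In the \emph{hypergraph case}, an assignment $U\to\{0,1\}$ is
\emph{admissible} if no edge inside $U$ is monochromatic. In the \emph{graph
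case}, it is admissible if the vertices with value $1$ are independent.

\begin{definition}
A \emph{local solution} is a family of distributions on admissible assignments,
one for each $U\subseteq V$ with $|U|\le t+3$, that agree on intersections. We
write $X_v$ for the value of $v$ and put $X_0=1$. We require that for all
$|U|\le t$ and $\kappa\in\{0,1\}^U$, the matrix
\[
M_\kappa(u,v)=\PP[X_U=\kappa,\ X_u=X_v=1]\qquad(u,v\in\{0\}\cup V)
\]
satisfies $M_\kappa+2^{-t}n^{-4}I\succeq0$.
\end{definition}

An admissible assignment to all of $V$ gives a local solution with
$M_\kappa\succeq0$. If there is one, then we can compute a rational local
solution in time $n^{O(t)}$, and we can impose an additional linear constraint
that this assignment satisfies. Indeed, it suffices to maximise the least
eigenvalue of the matrices $M_\kappa$ over a rational polytope, up to additive
error $2^{-t}n^{-4}$, with the ellipsoid method~\cite{GLS}.

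Let $V_0=V$ in the hypergraph case. In the graph case, fix $\gamma$ and let
$V_0=\{v:\PP[X_v=1]\ge\gamma\}$. All our upper bounds follow from one statement,
which we prove in Section~\ref{sec:main}.

\begin{theorem}\label{thm:round}
For every $\eps>0$, given a local solution, one can properly colour the
hypergraph or graph induced on $V_0$ with $n^\eps$ colours in time $n^{O(t)}$.
\end{theorem}

The first step is the standard correlation rounding argument~\cite{BRS,RT}.

\begin{lemma}\label{lem:cond}
Let $N\ge t$ and let $S\subseteq V_0$ be non-empty with $|S|\le N$. In time
$n^{O(t)}$ one can find $S_1\subseteq S$ of relative size $\Omega(1)$ and
vectors $(x_v)_{v\in S_1}$ of norm at most $1$ such that:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $\sum_{w\in S_1}\ip{x_v}{x_w}^2\le N/n^\delta$ for all $v\in S_1$;
\item in the graph case, $\ip{x_u}{x_v}\le-\gamma^2/2$ for every edge $uv$ in
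$S_1$;
\item in the hypergraph case,
$\ip{x_u}{x_v}+\ip{x_v}{x_w}+\ip{x_u}{x_w}\le-1+8/n^2$ for every edge $uvw$ in
$S_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|U|\le t$, let $\kappa$ be the random assignment to $U$. Write $p_v$ and
$C(v,w)$ for the means and covariances of the $X_v$ conditioned on $\kappa$.
Conditioning further on $X_w$ reduces the expected variance of $X_v$ by at least
$C(v,w)^2$. The quantity $\E_\kappa\E_{v\in S}\Var(X_v\mid\kappa)$ lies in
$[0,1]$, so it cannot drop by more than $1/t$ on each of $t$ successive
additions to $U$. Hence some $U$ satisfies
$\E_\kappa\E_{v,w\in S}C(v,w)^2\le1/t$.

In the graph case let $S_\kappa=\{v\in S:p_v\ge\gamma/2\}$. Its expected
relative size is at least $\gamma/2$. In the hypergraph case let $S_\kappa$ be
the larger of $\{v\in S:p_v\ge1/2\}$ and $\{v\in S:p_v<1/2\}$. In both cases
there is a constant $b>0$ such that $|S_\kappa|\ge b|S|$ with probability at
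least $b$. By Markov's inequality, some $\kappa$ with $|S_\kappa|\ge b|S|$ also
satisfies $\E_{v,w\in S}C(v,w)^2\le4/(bt)$ and has probability at least
$2^{-t}/n$. We find $U$ and $\kappa$ by exhaustive search. Let $S_1$ consist of
the $v\in S_\kappa$ with $\sum_{w\in S}C(v,w)^2\le8|S|/(b^2t)$. Then
$|S_1|\ge b|S|/2$.

Testing $M_\kappa$ against vectors of the form $(-\ip{p}{y},y)$ gives
$C+2n^{-2}I\succeq0$. So $(4C+8n^{-2}I)/(1+8n^{-2})$ is the Gram matrix of
vectors of norm at most $1$, and (a) holds. For an edge $uv$ of a graph,
$C(u,v)=-p_up_v\le-\gamma^2/4$, which gives (b). For an edge $uvw$, the
variables $Y=2X-1$ satisfy $Y_uY_v+Y_vY_w+Y_uY_w=-1$, and their conditional
means have the same sign. Hence their three covariances sum to at most $-1$,
which gives (c).
\end{proof}

\section{Covering the correlated pairs}\label{sec:cover}

In this section and the next, $S$ is any set of at most $n$ elements with
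vectors $x_v$ of norm at most $1$. Two distinct elements are
\emph{$\eta$-correlated} if $|\ip{x_u}{x_v}|\ge\eta$.

\begin{theorem}\label{thm:cover}
For all $\delta,\eta,\eps>0$ there is an integer $\ell$ with the following
property. Suppose that $|S|\le N$ and
$\sum_{w\in S}\ip{x_v}{x_w}^2\le N/n^\delta$ for all $v\in S$. In time
$n^{O(\log n)}$ one can find $S'\subseteq S$ of relative size at least
$n^{-\eps}$ and $\ell$ partitions of $S'$ into parts of size at most
$N/n^{\delta/4}$, such that every $\eta$-correlated pair in $S'$ lies in a part
of one of them.
\end{theorem}

It is essential that the bound on the size of the parts does not depend on
$\eta$ or $\eps$.

\subsection{Many partitions}

Let $L=\lceil\log^2n\rceil$. The next lemma adapts the heat kernel argument of
Arora, Barak, and Steurer~\cite{ABS} (see also~\cite{Ste}). We need it for
irregular graphs, with the size of a set measured by its cardinality, so we give
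a full proof.

\begin{lemma}\label{lem:many}
Under the hypotheses of Theorem~\ref{thm:cover}, there is
$c=c(\delta,\eta)>0$ such that one can find in polynomial time $L$ partitions of
$S$ into parts of size at most $N/n^{\delta/4}$, such that every
$\eta$-correlated pair lies in a part of at least $cL$ of them.
\end{lemma}

\begin{proof}
Put $K=n^\delta$. Let $W$ be a non-zero symmetric non-negative weighting of the
$\eta$-correlated pairs. Discard the isolated vertices, and normalise so that
the degrees $d_v=\sum_wW(v,w)$ sum to $1$. Write $\vol(B)=\sum_{v\in B}d_v$ and
$W(B)=\sum_{u,v\in B}W(u,v)$. We first find a non-empty set $B$ with
\begin{equation}\label{eq:small}
|B|\le N/K^{1/4}\qquad\text{and}\qquad W(B)\ge c_0\vol(B),
\end{equation}
where $c_0=c_0(\delta,\eta)>0$.

Call $v$ \emph{heavy} if $d_v>K^{1/2}/N$. There are at most $N/K^{1/2}$ heavy
vertices. If the set $B$ of heavy vertices has $W(B)\ge1/2$, we are done.
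Otherwise the ordered pairs $(u,v)$ with $v$ not heavy have total weight at
least $1/4$.

Let $A(u,v)=W(u,v)/\sqrt{d_ud_v}$. This matrix is symmetric, has non-negative
entries, and has operator norm $1$. Let $Y$ be the matrix with rows
$\sqrt{d_v}\,x_v\otimes x_v$, and let $Z$ be $Y$ with the heavy rows set to
zero. Both have Frobenius norm at most $1$, and $\ip{Y}{AZ}\ge\eta^2/4$. Thus
$\|AZ\|_F^2\ge\beta:=\eta^4/16$, and Jensen's inequality gives
$\|A^rZ\|_F^2\ge\beta^r$ for all $r\ge1$. The matrix $ZZ^{\mathsf T}$ is
non-negative with row sums at most $(K^{1/2}/N)(N/K)$, so its operator norm is
at most $K^{-1/2}$. Therefore
\[
F_r:=\|A^r\|_F^2\ \ge\ K^{1/2}\beta^r .
\]
Let $R=\lfloor\log K/(8\log(1/\beta))\rfloor$. The sequence $F_r$ is
non-increasing, with $F_0\le n$ and $F_R\ge K^{3/8}$. So some $r<R$ satisfies
$F_{r+1}\ge n^{-1/R}F_r\ge\lambda F_r$, where $\lambda=\beta^{9/\delta}$.

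Consider the non-negative vectors $f_v=(A^r+A^{r+1})e_v$. We have
$\sum_v\ip{f_v}{Af_v}\ge2F_{r+1}$ and $\sum_v\|f_v\|^2\le4F_r$. Put
$\theta_v=\|f_v\|_1K^{1/4}/N$ and $g_v=\max(f_v-\theta_v,0)$, entry by entry.
Then $g_v$ has at most $N/K^{1/4}$ non-zero entries, and
\[
\ip{g_v}{Ag_v}\ge\ip{f_v}{Af_v}-2\theta_v\|Af_v\|_1 .
\]
The numbers $\|f_v\|_1$ and $\|Af_v\|_1$ are the entries of
$(A^r+A^{r+1})\mathbf1$ and $A(A^r+A^{r+1})\mathbf1$. Both vectors have
Euclidean norm at most $2\sqrt N$, so $\sum_v\theta_v\|Af_v\|_1\le4K^{1/4}$. As
$F_{r+1}\ge K^{3/8}$, we obtain
\[
\sum_v\ip{g_v}{Ag_v}\ge F_{r+1}\ge\frac\lambda4\sum_v\|g_v\|^2 .
\]
Fix a non-zero $g=g_v$ with $\ip{g}{Ag}\ge\frac\lambda4\|g\|^2$. Let
$h(u)=g(u)^2/d_u$ and $B_\tau=\{u:h(u)>\tau\}$. Then
$\int_0^\infty\vol(B_\tau)\,d\tau=\|g\|^2$. By the Cauchy--Schwarz inequality,
\[
\int_0^\infty W(B_\tau)\,d\tau=\sum_{u,w}W(u,w)\min(h(u),h(w))
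\ge\frac{\ip{g}{Ag}^2}{\sum_{u,w}W(u,w)\max(h(u),h(w))}
\ge\frac{\lambda^2}{32}\|g\|^2 .
\]
So some $B_\tau$ satisfies~\eqref{eq:small}. There are polynomially many
candidates, and we try them all.\footnote{The weights used below have
polylogarithmic bit length. Computing square roots with polynomially many bits
therefore affects only the constant $c_0$.}

Make $B$ a part, delete it, and repeat until no weight remains. The remaining
elements become singletons. Each step keeps weight $W(B)$ inside a part and
removes weight at most $2\vol(B)$. We obtain a partition that keeps at least a
$c_0/2$ fraction of the total weight inside its parts.

Finally, construct $L$ partitions one after another. At each stage give a
correlated pair the weight $2^{-j}$, where $j$ is the number of earlier
partitions that keep it inside a part. Each stage multiplies the total weight by
at most $1-c_0/4$. At the end every pair has $2^{-j}\le n^2e^{-c_0L/4}$, and
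hence $j\ge c_0L/4$.
\end{proof}

\subsection{A net lemma}

For a set function $h$, write $h(i\mid G)=h(G\cup\{i\})-h(G)$. The reader should
think of $h$ as an entropy, normalised to have total at most $1$. We want a
small set $D$ such that every dense set nearly determines some element of $D$.
Later we pay for each element of $D$ in proportion to the error, so the error
has to be much smaller than $1/|D|$. The usual $\eps$-net argument only gives an
error of order $1/|D|$. We gain the extra factor by comparing many scales.

\begin{lemma}\label{lem:net}
For all $c,\eps>0$ there is an integer $m$ with the following property. Let
$\Omega$ be a finite non-empty set, and let $h\colon2^\Omega\to[0,1]$ satisfy
\begin{equation}\label{eq:submod}
h(i\mid G')\le h(i\mid G)+1/m\qquad
\text{for all $i$ and all $G\subseteq G'$ with $|G'|\le m$.}
\end{equation}
Then there are $s\in[m]$ and $D\subseteq\Omega$ with $|D|\le s$ such that every
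$T\subseteq\Omega$ with $|T|\ge c|\Omega|$ has a subset $G$ with $|G|\le s$ and
$\min_{i\in D}h(i\mid G)\le\eps/s$.
\end{lemma}

\begin{proof}
Call $s$ \emph{bad} for $h$ if no set $D$ works for this $s$. Let
$z_1,z_2,\dots$ be independent uniform elements of $\Omega$, and put
$g(P)=h(\{z_i:i\in P\})$ for finite $P\subseteq\NN$. Call $P$ \emph{$s$-free} if
$g(i\mid P\setminus\{i\})\ge\eps/s$ for all $i\in P$.

\medskip\noindent\emph{Step 1: bad scales give large free sets.}
We show that there are $c_1>0$ and $s_0$, depending only on $c$, such that for
every bad $s\ge s_0$,
\begin{equation}\label{eq:free}
\PP\bigl[\,[2s]\text{ contains an $s$-free set of size at least }c_1s\,\bigr]
\ge1/2 .
\end{equation}
This is double sampling combined with sample compression~\cite{HW,LW}. For
$P\subseteq[2s]$, let $\cl(P)=\{i\in[2s]:g(i\mid P)\le\eps/s\}$.

Choose a set $T$ which shows that $D=\{z_1,\dots,z_s\}$ does not work, and let
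$I=\{i:s<i\le2s,\ z_i\in T\}$. With probability at least $3/4$ we have
$|I|\ge cs/2$. Let $P\subseteq I$ maximise $g(P)-\eps|P|/s$. By maximality, $P$
is $s$-free and $I\subseteq\cl(P)$. By the choice of $T$, the set $\cl(P)$ is
disjoint from $[s]$.

Choose $c_1$ so that $[2s]$ has at most $2^{cs/4}$ subsets of size less than
$c_1s$. Permuting $z_1,\dots,z_{2s}$ at random does not change their law. A
fixed set of at least $cs/2$ positions avoids $[s]$ after such a permutation
with probability at most $2^{-cs/2}$. So the probability that some $P$ with
$|P|<c_1s$ has $|\cl(P)|\ge cs/2$ and $\cl(P)\cap[s]=\emptyset$ is at most
$2^{-cs/4}\le1/4$. This proves~\eqref{eq:free}.

\medskip\noindent\emph{Step 2: passing to a limit.}
Suppose that the lemma fails. Then for every $m$ there is a function
satisfying~\eqref{eq:submod} for which all $s\le m$ are bad. Each gives a random
point $g$ of the compact metrisable space of $[0,1]$-valued functions on the
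finite subsets of $\NN$. From now on, let $g$ be distributed as a subsequential
weak limit of these. Its law is invariant under finite permutations of $\NN$.
The conditions in~\eqref{eq:submod} and~\eqref{eq:free} are closed. Hence almost
surely $g(i\mid G')\le g(i\mid G)$ whenever $G\subseteq G'$,
and~\eqref{eq:free} holds for all $s\ge s_0$.

Give the elements of $\NN$ independent uniform labels in $[0,1]$. Among the
$s$-free subsets of $[2s]$ of size at least $c_1s$, let $P_s$ be the one with
the least sum of labels. Put $P_s=\emptyset$ if there is none. Permutations of
$[2s]$ act on the probability space, preserve the measure, and commute with the
definition of $P_{s'}$ for all $s'\ge s$.

\medskip\noindent\emph{Step 3: adding up the scales.}
For a finite $B\subseteq\NN$ and a real $x$, consider the events
\[
E_s=\{\,g(B)\ge x,\ B\subseteq P_s,\ P_s\ne\emptyset\,\}.
\]
Call $(B,x)$ \emph{reachable} if $\limsup_s\PP[E_s]>0$. By~\eqref{eq:free},
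$(\emptyset,0)$ is reachable. Put $c_2=c_1^2/20$. We show that if $(B,x)$ is
reachable, then so is $(B',x+c_2\eps)$ for some $B'$. Since $g\le1$, this is a
contradiction.

Fix $i\notin B$ and let $E_s'=E_s\cap\{i\in P_s\}$. Restrict $s$ to a
subsequence along which $\PP[E_s]\to\pi>0$ and the indicators of $E_s$ and
$E_s'$ converge weakly in $L^2$, to $\varphi\ge0$ and $\psi$ respectively. Then
$\|\varphi\|\ge\pi$. The event $E_s$ is invariant under permutations of
$[2s]\setminus B$, so $\varphi$ is invariant under all finite permutations of
$\NN\setminus B$. Averaging over the choice of $i$ gives, for large $s$,
\[
\E[\varphi\mathbf1_{E_s'}]
=\E\Bigl[\varphi\mathbf1_{E_s}\frac{|P_s\setminus B|}{2s-|B|}\Bigr]
\ge\frac{c_1}3\,\E[\varphi\mathbf1_{E_s}].
\]
Thus $\ip\varphi\psi\ge\frac{c_1}3\|\varphi\|^2$, and so
$\|\psi\|^2\ge\frac{c_1^2}9\|\varphi\|^2>2c_2\|\varphi\|^2$. Now
$\lim_s\lim_{s'}\PP[E_s\cap E_{s'}]=\|\varphi\|^2$, and the same holds for $E'$
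and $\psi$. So we can fix $s\ge|B|$ such that, for all large $s'$ in the
subsequence,
\[
\PP[E_s'\cap E_{s'}']\ge c_2\,\PP[E_s\cap E_{s'}]+c_2\pi^2 .
\]
Let $Q=(P_s\cap P_{s'})\setminus B$. By symmetry, the left-hand side equals
$\E[\mathbf1_{E_s\cap E_{s'}}|Q|/(2s-|B|)]$. Hence, with probability at least
$c_2\pi^2$, both $E_s$ and $E_{s'}$ hold and $|Q|\ge c_2s$. In that case
$B\cup Q$ is contained in the $s$-free set $P_s$. Adding the elements of $Q$ to
$B$ one at a time therefore increases $g$ by at least $\eps/s$ each time, and
$g(B\cup Q)\ge x+c_2\eps$. Moreover $B\cup Q\subseteq P_{s'}$.

The set $Q\subseteq[2s]$ has at most $4^s$ possible values. So one value occurs
in this way with probability at least $c_2\pi^24^{-s}$ for infinitely many $s'$.
For this value, $(B\cup Q,x+c_2\eps)$ is reachable.
\end{proof}

\subsection{Few partitions}

The following simple lemma will be used three times.

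\begin{lemma}\label{lem:select}
Suppose that each $v\in S$ has a set $\own(v)$ of at most $s$ tokens and a set
$\lst(v)$ of at most $\Lambda$ tokens, where $\Lambda\ge1$. In polynomial time
one can find $S'\subseteq S$ of relative size at least $\frac12(2\Lambda)^{-s}$
such that $\own(u)\cap\lst(v)\subseteq\own(v)$ for all $u,v\in S'$.
\end{lemma}

\begin{proof}
Select each token independently with probability $1/(2\Lambda)$. Keep $v$ if all
tokens of $\own(v)$ are selected and no token of $\lst(v)\setminus\own(v)$ is.
This happens with probability at least $\frac12(2\Lambda)^{-s}$, and the kept
elements have the required property. Derandomise by conditional expectations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Take the $L$ partitions and the constant $c$ of Lemma~\ref{lem:many}. Let
$f_i(v)$ be the part of $v$ in the $i$-th partition. Let $m$ be given by
Lemma~\ref{lem:net} for $c$ and $\eps/2$. For $G\subseteq[L]$, let $p_v(G)$ be
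the fraction of $u\in S$ that agree with $v$ on $G$, meaning $f_i(u)=f_i(v)$ for
all $i\in G$. Put
\[
h_v(G)=\log_n\frac1{p_v(G)}\in[0,1],\qquad
p_v(i\mid G)=\frac{p_v(G\cup\{i\})}{p_v(G)} .
\]

Fix $i$ and $G\subseteq G'$. Then $\E_v[p_v(i\mid G)/p_v(i\mid G')]\le1$, as one
sees by conditioning on the values of $v$ on $G'$ and summing over the possible
values of $f_i(v)$. So $h_v(i\mid G')>h_v(i\mid G)+1/m$ for at most an
$n^{-1/m}$ fraction of the $v$. There are only polylogarithmically many triples
$(i,G,G')$ with $|G'|\le m$. Hence $h_v$ satisfies~\eqref{eq:submod} for at
least half of the $v$.

For each such $v$, Lemma~\ref{lem:net} gives a pair $(s,D)$, which we find by
exhaustive search in time $2^Ln^{O(1)}$. There are polylogarithmically many
possible pairs. Keep the elements with the most popular one.

Let $\own(v)=\{(i,f_i(v)):i\in D\}$. Put the token $(i,a)$ in $\lst(v)$ if
$i\in D$ and there is $G$ with $|G|\le s$ such that, among the $u\in S$ that
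agree with $v$ on $G$, at least an $n^{-\eps/(2s)}$ fraction have $f_i(u)=a$.
Then $|\lst(v)|\le s(L+1)^sn^{\eps/(2s)}$. Lemma~\ref{lem:select} gives a set
$S'$ whose relative size in $S$ is at least
$n^{-\eps/2}/(\log n)^{O(1)}\ge n^{-\eps}$.

Let $u,v\in S'$ be $\eta$-correlated. They agree on a set $T$ of at least $cL$
coordinates. So there are $G\subseteq T$ with $|G|\le s$ and $i\in D$ such that
$p_u(i\mid G)\ge n^{-\eps/(2s)}$. As $u$ and $v$ agree on $G$, the token
$(i,f_i(u))$ lies in $\lst(v)$. Therefore $f_i(u)=f_i(v)$. The partitions
indexed by $D$ have the required property, and we may take $\ell=m$.
\end{proof}

\section{From pairs to triples}\label{sec:triples}

Call three distinct elements $u,v,w$ an \emph{$\eta$-tight triple} if
$\ip{x_u}{x_v}+\ip{x_v}{x_w}+\ip{x_u}{x_w}\le-1+\eta$.

\begin{proposition}\label{prop:triples}
For every $\eps>0$ there is $\eta>0$ such that the following holds for every
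constant $\ell$. Suppose we are given $\ell$ partitions of $S$ such that every
$\eta$-correlated pair lies in a part of one of them. In polynomial time one can
find $S'\subseteq S$ of relative size at least $n^{-\eps}$ such that every
$\eta$-tight triple in $S'$ lies in a part of one of them.
\end{proposition}

The order of the quantifiers matters: $\eta$ must not depend on $\ell$, because
in Theorem~\ref{thm:cover} the number $\ell$ depends on $\eta$. For the rest of
this section, put
\[
\lambda=\eps/4,\qquad a_0=4^{-1-1/\lambda},\qquad R=\lceil4/\eps\rceil,
\]
and let $\eta$ be sufficiently small in terms of these three numbers.

Write $f_i(v)$ for the part of $v$ in the $i$-th partition, and put $f_0(v)=v$.
The \emph{pattern} of $u$ and $v$ is
$J(u,v)=\{i\in[\ell]:f_i(u)=f_i(v)\}$. In particular $J(v,v)=[\ell]$.

\subsection{Making all vertices look alike}

The \emph{type} of a pair of distinct elements is
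$(J(u,v),\lfloor\ip{x_u}{x_v}/\eta\rfloor)$. The number of types is constant.
Let $M=\lceil2(\ell+1)/\eta\rceil$. A \emph{sunflower} of type $\tau=(J,j)$ at
$v$ is a set of $M$ elements, called \emph{petals}, such that each petal forms a
pair of type $\tau$ with $v$, and any two petals have pattern exactly $J$. The
next lemma is a version of F\"uredi's intersection semilattice
theorem~\cite{Fur}, and has essentially the same proof.

\begin{lemma}\label{lem:furedi}
In polynomial time one can find $S_1\subseteq S$ of relative size $\Omega(1)$
such that, for every type that occurs in $S_1$, every $v\in S_1$ has a sunflower
of this type inside $S_1$.
\end{lemma}

\begin{proof}
We work in rounds. Let $\mathcal T$ be the set of types that occur at the start
of a round. Repeatedly delete an element that has no sunflower of some type in
$\mathcal T$ among the remaining elements, and record that type. If at least
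half of the elements survive, they form $S_1$.

Otherwise a constant fraction of the elements were deleted with the same
recorded type $\tau=(J,j)$. For each such $v$, take an inclusion-maximal partial
sunflower of type $\tau$ among the elements present when $v$ was deleted. It has
fewer than $M$ petals. Let $\own(v)=\{(i,f_i(v)):0\le i\le\ell\}$. Let $\lst(v)$
consist of the tokens $(i,f_i(z))$ with $z$ a petal and
$i\in\{0,\dots,\ell\}\setminus J$. These two sets are disjoint.

Suppose that $u$ was deleted after $v$ and that their pair has type $\tau$. By
maximality, $u$ is a petal or agrees with a petal in a coordinate outside $J$.
So $\own(u)$ meets $\lst(v)$. Lemma~\ref{lem:select} therefore gives a constant
fraction of these elements among which $\tau$ does not occur. We start the next
round with them. Each round eliminates a type, so the number of rounds is
constant.
\end{proof}

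For $J\subseteq[\ell]$ define
\[
a(J)=\max\{\,|\ip{x_u}{x_v}|:\ u,v\in S_1,\ u\ne v,\ J(u,v)\subseteq J\,\},
\]
with $a(J)=0$ if there is no such pair. The function $a$ is monotone, and
$a(\emptyset)\le\eta$ by hypothesis. We now attach to each $v$ a vector $m_J(v)$
that plays the role of the component of $x_v$ visible to the partitions in $J$.

\begin{lemma}\label{lem:components}
One can compute vectors $m_J(v)$ of norm at most $1$, for $v\in S_1$ and
$J\subseteq[\ell]$, such that for all $v,y\in S_1$ and $J,J'\subseteq[\ell]$:
\begin{align}
\ip{x_v}{m_J(v)}&\ge a(J)-\eta,\label{eq:m1}\\
|\ip{x_y}{m_J(v)}|&\le a(J\cap J(v,y))+\eta,\label{eq:m2}\\
|\ip{m_J(v)}{m_{J'}(y)}|&\le a(J\cap J'\cap J(v,y))+\eta.\label{eq:m3}
\end{align}
\end{lemma}

\begin{proof}
If $a(J)=0$, put $m_J(v)=0$. Otherwise take a pair that attains $a(J)$. Let
$(J_0,j)$ be its type, so that $J_0\subseteq J$, and let $\sigma$ be the sign of
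its inner product. Take a sunflower of this type at $v$, and let $m_J(v)$ be
$\sigma$ times the average of the vectors of its petals. Then~\eqref{eq:m1}
holds.

In each coordinate of $\{0,\dots,\ell\}\setminus J_0$ the petals have distinct
values. So for any $y$, all but at most $\ell+1$ petals $z$ satisfy
\[
z\ne y\qquad\text{and}\qquad J(z,y)\subseteq J\cap J(v,y).
\]
This gives~\eqref{eq:m2}, even with error $(\ell+1)/M\le\eta/2$ in place of
$\eta$. For~\eqref{eq:m3}, apply this bound to each petal $z'$ of the sunflower
that defines $m_{J'}(y)$. All but at most $\ell+1$ of these petals satisfy
$J(v,z')\subseteq J'\cap J(v,y)$, and the exceptional ones contribute at most
$\eta/2$.
\end{proof}

If $a([\ell])<1/4$, then $S_1$ contains no tight triple and we are done. So
assume that $a([\ell])\ge1/4$. We next find a set of partitions that carries a
constant correlation and cannot be split.

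\begin{lemma}\label{lem:irreducible}
One can find $J^*\subseteq[\ell]$ with $a(J^*)\ge a_0$, and $S_2\subseteq S_1$
of relative size $\Omega(n^{-\lambda})$, such that for all $u,v\in S_2$,
\[
a(J^*\cap J(u,v))\ge a(J^*)/4\quad\Longrightarrow\quad J^*\subseteq J(u,v).
\]
\end{lemma}

\begin{proof}
Let $p_v(J)$ be the fraction of $S_1$ that agrees with $v$ on $J$. For each $v$,
start from $J=[\ell]$. While there is $J'\subseteq J$ with $a(J')\ge a(J)/4$ and
$p_v(J')>n^\lambda p_v(J)$, replace $J$ by $J'$. As $1/n\le p_v\le1$, this stops
after at most $1/\lambda$ steps, so the final set has $a(J)\ge a_0$. Let $J^*$
be the most popular final set, and keep the elements that end with it.

The tokens are now tuples of values on $J^*$. Let $\own(v)$ contain only the
tuple of $v$. Put a tuple in $\lst(v)$ if, for some $J\subseteq J^*$, it is the
tuple of at least an $n^{-\lambda}$ fraction of the elements of $S_1$ that agree
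with $v$ on $J$. Then $|\lst(v)|\le2^\ell n^\lambda$. Let $S_2$ be given by
Lemma~\ref{lem:select} with $s=1$.

Suppose that $u,v\in S_2$ and that $J=J^*\cap J(u,v)$ has $a(J)\ge a(J^*)/4$.
The process for $u$ stopped at $J^*$, so $p_u(J^*)\ge n^{-\lambda}p_u(J)$. Hence
the tuple of $u$ lies in $\lst(v)$, and it must equal the tuple of $v$.
\end{proof}

\subsection{The extremal case of Bessel's inequality}

Let $\Gamma$ be the graph on $S_2$ in which distinct $u$ and $v$ are adjacent if
\[
|\ip{x_u+x_v}{m_{J^*}(y)}|\le6\eta^{1/4}\qquad\text{for all }y\in S_1.
\]

\begin{lemma}\label{lem:bessel}
Every $\eta$-tight triple in $S_2$ lies in a part of one of the partitions or
contains an edge of $\Gamma$.
\end{lemma}

\begin{proof}
Let $u,v,w$ be a tight triple that lies in no part. Then the patterns
$A=J(u,v)$, $B=J(v,w)$, and $C=J(u,w)$ are pairwise disjoint. Put
$\sigma=a(A)+a(B)+a(C)$. Tightness gives $\sigma\ge1-\eta$.

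For $y\in\{u,v,w\}$, let
\[
r_y=x_y-m_A(y)-m_B(y)-m_C(y).
\]
Expand $\|r_y\|^2$, and use~\eqref{eq:m1}, \eqref{eq:m3}, and
$a(\emptyset)\le\eta$. This gives
\[
0\le\|r_y\|^2\le1-2(\sigma-3\eta)+(\sigma+3\eta)+12\eta=1-\sigma+21\eta .
\]
Hence $\sigma\le1+21\eta$ and $\|r_y\|\le5\sqrt\eta$. The three numbers
$a(A)+\ip{x_u}{x_v}$, $a(B)+\ip{x_v}{x_w}$, and $a(C)+\ip{x_u}{x_w}$ are
non-negative and sum to at most $\sigma-1+\eta$. So each is at most $22\eta$.

Next, pair the decomposition of $x_v$ with $m_{J^*}(v)$. By~\eqref{eq:m1}
and~\eqref{eq:m3},
\[
a(J^*)-\eta\le a(J^*\cap A)+a(J^*\cap B)+a(J^*\cap C)+3\eta+5\sqrt\eta .
\]
Since $a(J^*)\ge a_0$ and $\eta$ is small, one of the first three terms on the
right is at least $a(J^*)/4$. By Lemma~\ref{lem:irreducible}, $J^*$ is contained
in one of $A,B,C$. By symmetry we may assume that $J^*\subseteq A$. We show that
$uv$ is an edge of $\Gamma$.

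Decompose $x_v$ in the inequality $\ip{x_u}{x_v}\le-a(A)+22\eta$.
By~\eqref{eq:m2}, the terms with $m_B(v)$ and $m_C(v)$ have absolute value at
most $2\eta$. Thus
\[
\ip{x_u}{m_A(v)}\le-a(A)+26\eta+5\sqrt\eta .
\]
Decomposing $x_u$ in the same way and using~\eqref{eq:m3} gives
\[
\ip{m_A(u)}{m_A(v)}\le-a(A)+30\eta+10\sqrt\eta .
\]
Both $m_A(u)$ and $m_A(v)$ have squared norm at most $a(A)+\eta$. Therefore
\[
\|m_A(u)+m_A(v)\|^2\le62\eta+20\sqrt\eta\le25\sqrt\eta .
\]

Finally, let $y\in S_1$. The set $J^*$ is disjoint from $B$ and $C$.
By~\eqref{eq:m3}, each of $m_B(u)$, $m_C(u)$, $m_B(v)$, and $m_C(v)$ has inner
product at most $2\eta$ with $m_{J^*}(y)$ in absolute value. Hence
\[
|\ip{x_u+x_v}{m_{J^*}(y)}|\le5\eta^{1/4}+8\eta+10\sqrt\eta\le6\eta^{1/4}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:triples}]
By Lemma~\ref{lem:bessel}, it suffices to find a large independent set in
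$\Gamma$. Suppose that $v_1,\dots,v_j$ is an odd cycle of $\Gamma$. Then
$2x_{v_1}$ is the alternating sum of the $j$ vectors $x_{v_i}+x_{v_{i+1}}$, with
indices modulo $j$. Pairing with $m_{J^*}(v_1)$ and using~\eqref{eq:m1} gives
$2(a_0-\eta)\le6j\eta^{1/4}$. As $\eta$ is small, $\Gamma$ has no odd cycle of
length at most $2R+1$.

We finish with the usual ball-growing argument (cf.~\cite{KST}). Let
$L_0,L_1,\dots$ be the distance layers around a vertex of $\Gamma$, and let $j$
be least with $|L_{j+1}|\le n^{1/R}|L_j|$. Then $j<R$, so $L_j$ is independent.
Together with its neighbours it has at most $3n^{1/R}|L_j|$ vertices. Put $L_j$
into $S'$, delete it and its neighbours, and repeat. The resulting independent
set has relative size $\Omega(n^{-\lambda-1/R})\ge n^{-\eps}$ in $S$.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
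Let $N_j=t\,n^{j\delta/4}$. We prove the following claim by induction on $j$.
\begin{quote}
For every $\eps>0$, every $S\subseteq V_0$ with $|S|\le N_j$ can be properly
coloured with $n^\eps$ colours in time $n^{O(t)}$.
\end{quote}
The case $j=\lceil4/\delta\rceil$ is the theorem. The same local solution is
used at every depth of the recursion.

For $j=0$, the local solution contains a distribution on admissible assignments
to $S$. In the hypergraph case, any assignment in its support is a proper
2-colouring. In the graph case, for every $S'\subseteq S$ the support contains
an independent set that covers a $\gamma$ fraction of $S'$. Choosing such sets
greedily gives $O(\log n)$ colours.

Let $j\ge1$. It suffices to find an independent set of relative size
$n^{-\eps/2}$ in any non-empty $S\subseteq V_0$ with $|S|\le N_j$. Removing such
sets repeatedly then gives $O(n^{\eps/2}\log n)$ colours.

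In the graph case put $\eta=\gamma^2/2$. In the hypergraph case take $\eta$ from
Proposition~\ref{prop:triples} with parameter $\eps/8$. Apply
Lemma~\ref{lem:cond} with $N=N_j$, and then Theorem~\ref{thm:cover} with
parameters $\delta$, $\eta$, and $\eps/8$. We obtain a subset of relative size
$\Omega(n^{-\eps/8})$ and $\ell$ partitions of it into parts of size at most
$N_{j-1}$. In the graph case every edge in this subset is an $\eta$-correlated
pair. In the hypergraph case every edge is an $\eta$-tight triple, and we apply
Proposition~\ref{prop:triples} as well.

In both cases we have a set $S'$ of relative size $\Omega(n^{-\eps/4})$ in which
every edge lies in a part of one of the $\ell$ partitions. By induction, colour
each part with $n^{\eps/(8\ell)}$ colours. Give each vertex of $S'$ the tuple of
its $\ell$ colours. This colouring is proper and uses at most $n^{\eps/8}$
colours. Its largest class has relative size
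$\Omega(n^{-3\eps/8})\ge n^{-\eps/2}$ in $S$. We made polynomially many
recursive calls, so the time bound holds.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:hyper} and~\ref{thm:graph}]
Run the construction with $\delta/3$ in place of $\delta$, so that
$n^{O(t)}\le2^{O(n^\delta)}$. For a 2-colourable 3-uniform hypergraph, compute a
local solution and apply Theorem~\ref{thm:round}.

For a graph with an independent set of size $\gamma n$, compute a local solution
with $\sum_v\PP[X_v=1]\ge\gamma n$. At least $\gamma n/2$ vertices have
$\PP[X_v=1]\ge\gamma/2$. Colour them by Theorem~\ref{thm:round} and return the
largest class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}, (i)$\Rightarrow$(ii)]
Again use $\delta/3$ in place of $\delta$, so that $2(t+3)\le n^\delta$. For
$(k,q)=(3,2)$, a sum-of-squares solution of this degree gives a local solution.
For $k=2$, average the solution over permutations of the colours, and let $X_v$
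indicate that $v$ has the first colour. This is a local solution with $V_0=V$
for $\gamma=1/q$. In both cases, apply Theorem~\ref{thm:round}.
\end{proof}

\section{Conclusions}

Our algorithms do not run in polynomial time. Whether $n^\eps$ colours can be
achieved in polynomial or quasi-polynomial time remains open. We use the
subexponential time essentially, to make the pieces shrink by a polynomial
factor at each level of the recursion. The results also do not rule out hardness
under reductions of quasi-polynomial size.

Lemma~\ref{lem:net} is proved by compactness, and we have no explicit bound on
the number of partitions. An effective version would show how small the number
of colours can be as a function of the running time.

For the remaining pairs $(k,q)$, Theorem~\ref{thm:class} shows that
sum-of-squares of subpolynomial degree needs a polynomial number of colours. It
would be interesting to know whether random instances give the worst exponent.

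\appendix
\section{The lower bound}\label{app:lower}

We prove the implication (ii)$\Rightarrow$(i) of Theorem~\ref{thm:class} by the
argument of Grigoriev~\cite{Gri}, Schoenebeck~\cite{Sch}, and
Tulsiani~\cite{Tul}. Suppose that (i) fails. If $q\ge3$, put $(r,p)=(3,3)$.
Otherwise $q=2$ and $k\ge4$, and we put $(r,p)=(4,2)$. In both cases $r\le k$
and $p\le q$.

Let $\alpha=1/100$. Choose $\lceil n^{1+\alpha}\rceil$ independent uniform
$k$-tuples $(v_1,\dots,v_k)$ of distinct vertices as the edges. For each of
them, impose the equation $y_{v_1}+\dots+y_{v_r}=1$ over $\mathbb F_p$. As $p$
divides $r$, no constant assignment satisfies it. So it suffices to show that
the chromatic number is polynomial and that these equations have a
sum-of-squares solution of polynomial degree.

A fixed set of $\lceil n^{1-\alpha/(2k)}\rceil$ vertices is independent with
probability $\exp(-\Omega(n^{1+\alpha/2}))$. By a union bound, with high
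probability the chromatic number is $\Omega(n^{\alpha/(2k)})$.

Let $1\le j\le n^\alpha$. The probability that some $j$ equations contain at
least $1.1j$ repeated occurrences of variables is at most
$\bigl(O(n^{\alpha-0.1}j^{0.1})\bigr)^j$, and these bounds sum to $o(1)$. So we
may assume that among any $j\le n^\alpha$ equations, at least
$(r-2.2)j\ge0.8j$ variables occur exactly once. Every linear combination of them
with non-zero coefficients then involves at least $0.8j$ variables.

Let $d=\lfloor n^\alpha/100\rfloor$ and $\omega=e^{2\pi i/p}$. Call a linear
form $\phi$ in at most $d$ variables \emph{derived} if some equation $\phi=b$ is
a combination of at most $n^\alpha/4$ of our equations. By the previous
paragraph, this combination is unique and uses at most $1.25d$ equations. Hence
sums and differences of derived forms are derived, provided that they involve at
most $d$ variables. Set $\widetilde\E\,\omega^\phi=\omega^b$ for derived $\phi$,
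and $\widetilde\E\,\omega^\phi=0$ otherwise. This functional respects all the
equations. On forms in at most $d/2$ variables, having a derived difference is
an equivalence relation. The moment matrix is block diagonal with respect to it,
and each block is positive semidefinite of rank one. So $\widetilde\E$ is a
sum-of-squares solution of degree $\Omega(n^\alpha)$, and (ii) fails.

\begin{thebibliography}{DKYY26}
\small
\bibitem[AK98]{AK} N.~Alon and N.~Kahale. Approximating the independence number
via the $\vartheta$-function. \emph{Math.\ Programming} 80, 1998.
\bibitem[AKMR96]{AKMR} N.~Alon, P.~Kelsen, S.~Mahajan, and H.~Ramesh.
Approximate hypergraph coloring. \emph{Nordic J.\ Comput.} 3, 1996.
\bibitem[Ana26]{Anand} E.~Anand. Coloring 3-colorable graphs with $O(n^{4/23})$
colors via a Gaussian-cover recursion. arXiv:2610.01071, 2026.
\bibitem[ABS15]{ABS} S.~Arora, B.~Barak, and D.~Steurer. Subexponential
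algorithms for unique games and related problems. \emph{J.~ACM} 62, 2015.
\bibitem[AG11]{AG} S.~Arora and R.~Ge. New tools for graph coloring.
\emph{APPROX}, 2011.
\bibitem[AD22]{AD} A.~Atserias and V.~Dalmau. Promise constraint satisfaction
and width. \emph{SODA}, 2022.
\bibitem[BHL26]{BHL} N.~Bansal, N.~Huang, and E.~Lee. Improved SDP-based
algorithm for coloring 3-colorable graphs. arXiv:2602.05904, 2026.
\bibitem[BRS11]{BRS} B.~Barak, P.~Raghavendra, and D.~Steurer. Rounding
semidefinite programming hierarchies via global correlation. \emph{FOCS}, 2011.
\bibitem[BBKO21]{BBKO} L.~Barto, J.~Bul\'in, A.~Krokhin, and J.~Opr\v{s}al.
Algebraic approach to promise constraint satisfaction. \emph{J.~ACM} 68, 2021.
\bibitem[CF96]{CF} H.~Chen and A.~Frieze. Coloring bipartite hypergraphs.
\emph{IPCO}, 1996.
\bibitem[CS08]{CS} E.~Chlamt\'a\v{c} and G.~Singh. Improved approximation
guarantees through higher levels of SDP hierarchies. \emph{APPROX}, 2008.
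\bibitem[DKYY26]{DKYY} K.~Deguchi, K.~Kawarabayashi, H.~Yoneda, and M.~Yoneda.
An $O(n^{0.1537})$-coloring algorithm for 3-colorable graphs. arXiv:2610.35859,
2026.
\bibitem[DRS05]{DRS} I.~Dinur, O.~Regev, and C.~Smyth. The hardness of 3-uniform
hypergraph coloring. \emph{Combinatorica} 25, 2005.
\bibitem[FMW26]{FMW} Y.~Fei, D.~Minzer, and S.~Wang. On the hardness of 4-to-1
games with perfect completeness. arXiv:2610.12378, 2026.
\bibitem[FLS04]{FLS} U.~Feige, M.~Langberg, and G.~Schechtman. Graphs with tiny
vector chromatic numbers and huge chromatic numbers. \emph{SIAM J.\ Comput.} 33,
2004.
\bibitem[F\"ur83]{Fur} Z.~F\"uredi. On finite set-systems whose every
intersection is a kernel of a star. \emph{Discrete Math.} 47, 1983.
\bibitem[Gri01]{Gri} D.~Grigoriev. Linear lower bound on degrees of
Positivstellensatz calculus proofs for the parity. \emph{Theoret.\ Comput.\
Sci.} 259, 2001.
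\bibitem[GLS88]{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem[GJ24]{GJ} V.~Guruswami and R.~Jain. Exponential time approximation for
coloring 3-colorable graphs. arXiv:2406.15563, 2024.
\bibitem[HW87]{HW} D.~Haussler and E.~Welzl. $\eps$-nets and simplex range
queries. \emph{Discrete Comput.\ Geom.} 2, 1987.
\bibitem[KMS98]{KMS} D.~Karger, R.~Motwani, and M.~Sudan. Approximate graph
coloring by semidefinite programming. \emph{J.~ACM} 45, 1998.
\bibitem[KS17]{KS} S.~Khot and R.~Saket. Hardness of coloring 2-colorable
12-uniform hypergraphs with $2^{(\log n)^{\Omega(1)}}$ colors. \emph{SIAM J.\
Comput.} 46, 2017.
\bibitem[KST84]{KST} H.~Kierstead, E.~Szemer\'edi, and W.~Trotter. On coloring
graphs with locally small chromatic number. \emph{Combinatorica} 4, 1984.
\bibitem[KMOW17]{KMOW} P.~Kothari, R.~Mori, R.~O'Donnell, and D.~Witmer. Sum of
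squares lower bounds for refuting any CSP. \emph{STOC}, 2017.
\bibitem[KNS01]{KNS} M.~Krivelevich, R.~Nathaniel, and B.~Sudakov. Approximating
coloring and maximum independent sets in 3-uniform hypergraphs.
\emph{J.~Algorithms} 41, 2001.
\bibitem[LW86]{LW} N.~Littlestone and M.~Warmuth. Relating data compression and
learnability. Manuscript, 1986.
\bibitem[NT26]{NT} I.~Narang and Y.~Tang. Improved SDP coloring of 3-colorable
graphs from recursive Gaussian certificates. arXiv:2609.33684, 2026.
\bibitem[OAI26]{OAI} OpenAI. Hardness of finding large independent sets in
three-colorable graphs. Preprint, \url{github.com/openai/math}, 2026.
\bibitem[RT12]{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global
cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.
\bibitem[Sch08]{Sch} G.~Schoenebeck. Linear level Lasserre lower bounds for
certain $k$-CSPs. \emph{FOCS}, 2008.
\bibitem[Ste10]{Ste} D.~Steurer. \emph{On the Complexity of Unique Games and
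Graph Expansion}. PhD thesis, Princeton University, 2010.
\bibitem[Tul09]{Tul} M.~Tulsiani. CSP gaps and reductions in the Lasserre
hierarchy. \emph{STOC}, 2009.
\bibitem[W\v{Z}20]{WZ} M.~Wrochna and S.~\v{Z}ivn\'y. Improved hardness for
$H$-colourings of $G$-colourable graphs. \emph{SODA}, 2020.
\end{thebibliography}

\end{document}
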